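\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Sn}{\mathcal{S}_n}
\newcommand{\Gr}{\mathcal{G}r}
\newcommand{\Fl}{\mathcal{F}l}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\gln}{\mathfrak{gl}_n}
\newcommand{\tl}{\trianglelefteq}
\newcommand{\tw}{\mathbin{\widetilde{\times}}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\PHilb}{\mathrm{PHilb}}
\newcommand{\CPHilb}{\mathrm{CPHilb}}
\newcommand{\Spr}{\mathrm{Spr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\triv}{triv}

\newtheorem{theorem}{Theorem}[section]
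\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Springer fibers and coherent sheaves]{From generalized affine Springer fibers to coherent sheaves on Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for every reductive group and every representation, the homology of the generalized affine Springer fiber of a vector in general position is finitely generated over the Coulomb branch algebra. This implies the conjecture of Gorsky, Kivinen and Oblomkov that the sheaf attached to a regular semisimple affine Springer fiber is coherent. It also attaches a coherent sheaf on the Hilbert scheme of the plane to every reduced plane curve singularity. In addition, we determine the module over the rational Cherednik algebra given by the parabolic Hilbert schemes of $\{x^m=y^n\}$ for arbitrary $m$ and $n$. It has minimal support, as Gorsky, Simental and Vazirani expected. The main tool is a stability property of the intersections of a fiber with distant Schubert cells, which needs neither purity nor a torus action.
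\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Hilbert schemes on singular curves}
Let $C=\{f(x,y)=0\}$ be a plane curve singularity, where $f\in\C[[x]][y]$ is monic of degree $n$ and $f(0,y)=y^n$. Let $\Hilb(C)=\sqcup_\ell\Hilb_\ell(C)$ be its punctual Hilbert scheme. Much of the interest in its homology comes from the conjectures of Oblomkov, Rasmussen and Shende \cite{ORS}, which compare it with the homology of the link of $C$.

For $C=\{x^m=y^n\}$ with $m,n$ coprime, Gorsky, Simental and Vazirani \cite{GSV} identified the localized equivariant homology of $\Hilb(C)$ with a simple module over the spherical rational Cherednik algebra. Their argument works with isolated torus fixed points. A general singularity has no torus action, and what remains of the Cherednik algebra is its commutative limit $\C[\mathrm{Sym}^n\C^2]$, which still acts \cite{GK}.

Knot theory suggests what should replace the Cherednik module. In the picture of \cite{GNR,OR}, a braid on $n$ strands gives a complex of coherent sheaves on $\Hilb_n(\C^2)$, and adding a full twist corresponds to tensoring with $\cO(1)$. The curve whose braid is that of $C$ with $k$ full twists added is
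\[
C_k:=\{x^{nk}f(x,y/x^k)=0\}.
\]
Our first result shows that Hilbert schemes of curves behave in the same way.

\begin{theorem}\label{thm:curves}
Let $C$ be any reduced plane curve singularity as above, with $n\ge2$. There is a $(\C^*)^2$-equivariant coherent sheaf $\cF_C$ on $\Hilb_n(\C^2)$ such that $\cF_{C_k}\cong\cF_C\otimes\cO(k)$ for all $k\geq 0$, and such that for $k\gg0$
\[
H^0\bigl(\Hilb_n(\C^2),\cF_C\otimes\cO(k)\bigr)\cong H_*(\Hilb(C_k))
\]
and the higher cohomology vanishes. For a suitable linearization of $\cO(1)$, the torus weights record the number of points and the homological degree. The support of $\cF_C$ consists of subschemes lying set-theoretically on a fixed coordinate axis.
\end{theorem}

For a partition $\nu$, put $\mathsf n(\nu)=\sum(i-1)\nu_i$, and let $\nu^t$ be its transpose.

\begin{corollary}\label{cor:betti}
There are a Laurent monomial $\mathsf m$ in $q,t$ and rational functions $\Gamma_\nu(q,t)$, indexed by the partitions of $n$, such that for $k\gg0$
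\[
\sum_{\ell,i}\dim H_i(\Hilb_\ell(C_k))\,q^\ell t^i
=\mathsf m^k\sum_{\nu\vdash n}\Gamma_\nu(q,t)\,q^{k\mathsf n(\nu)}(qt^2)^{-k\mathsf n(\nu^t)}.
\]
\end{corollary}

Note that the left hand side involves actual Betti numbers, not virtual ones.

\begin{example}
For the cusp $C=\{y^2=x^3\}$ we have $C_k=\{y^2=x^{2k+3}\}$, and the series equals
\[
\frac{1-(q^2t^2)^{k+2}}{(1-q)(1-q^2t^2)}.
\]
Its two terms correspond to the two partitions of $2$, with $\mathsf m=qt^2$.
\end{example}

\subsection{Affine Springer fibers}
Put $\KK=\C((\epsilon))$ and $\OO=\C[[\epsilon]]$. Let $G$ be a connected complex reductive group with Lie algebra $\fg$. For $\gamma\in\fg_\KK$, let $\Spr(\gamma)$ be its affine Springer fiber in the affine Grassmannian. Gorsky, Kivinen and Oblomkov \cite{GKO} made
\[
\mathbb F_\gamma:=\bigoplus_{k\ge0}H_*\bigl(\Spr(\epsilon^k\gamma)\bigr)
\]
into a graded module over a commutative graded algebra $\bigoplus_{k\ge0}\cA_k$. The variety $\Proj\bigoplus_{k\geq 0}\cA_k$ is a partial resolution of the trigonometric commuting variety of the Langlands dual group. For $G=\GL_n$ it is $\Hilb_n(\C^*\times\C)$. They thus obtained a quasi-coherent sheaf $\cF_\gamma$ on this variety, and they conjectured that it is coherent. We prove their conjecture for all $G$.

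\begin{theorem}\label{thm:GKO}
Let $\gamma\in\fg_\KK$ be a nonzero regular semisimple element.
\begin{itemize}
\item[(a)] The module $\mathbb F_\gamma$ is finitely generated, so $\cF_\gamma$ is coherent. The same holds for homology equivariant under a torus of $G$ centralizing $\gamma$.
\item[(b)] For $k\gg0$ we have $H^0(\cF_{\epsilon^k\gamma})=H_*(\Spr(\epsilon^k\gamma))$ and $H^{>0}(\cF_{\epsilon^k\gamma})=0$.
\item[(c)] If $G$ is semisimple and $\gamma$ is elliptic, then the series
\[
\sum_{k\ge0}\sum_i\dim H_i(\Spr(\epsilon^k\gamma))\,t^iz^k
\]
is a rational function of $t$ and $z$.
\end{itemize}
\end{theorem}

\subsection{Coulomb branches and generalized affine Springer fibers}
Both theorems are special cases of one statement. Let $N$ be a finite-dimensional representation of $G$, and let $\cA(G,N)$ be the Coulomb branch algebra of Braverman, Finkelberg and Nakajima \cite{BFN}. For $v\in N_\KK$ it acts on the homology of the generalized affine Springer fiber
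\[
\Spr(v):=\{[g]\in G_\KK/G_\OO : g^{-1}v\in N_\OO\},
\]
see \cite{HKW,GK}. For a cocharacter $\lambda$ of $G$ and $j\in\Z$, let $N_{\lambda\le j}\subseteq N$ be the sum of the $\lambda$-weight spaces of weight at most $j$.

\begin{definition}\label{def:transverse}
We call $v\in N_\KK$ \emph{transverse} if its orbit meets every subspace $N_{\lambda\le j}$ with $j\ge0$ transversally. That is, over $\overline\KK$ we require
\[
\fg\cdot v'+N_{\lambda\le j}=N\qquad\text{for all }v'\in (G\cdot v)\cap N_{\lambda\le j}.
\]
\end{definition}

The transverse vectors are the $\KK$-points of a dense open subset of $N$, see Lemma \ref{lem:generic}. The main result of the paper is the following.

\begin{theorem}\label{thm:main}
Let $G$ and $N$ be arbitrary, and let $v\in N_\KK$ be transverse. Then $H_*(\Spr(v))$ is a finitely generated $\cA(G,N)$-module. The same holds for $H_*^S(\Spr(v))$, where $S\subseteq G$ is any torus fixing $v$.
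\end{theorem}

The proof does not compute any homology. We cut $\Spr(v)$ by the Schubert cells $\Gr^\lambda$. Each dominant coweight $\mu$ gives an element $r_\mu\in\cA(G,N)$, whose leading term maps the homology of the piece in $\Gr^\lambda$ to that of the piece in $\Gr^{\lambda+\mu}$. Using Hensel's lemma, we show that this leading term is an isomorphism once $\lambda$ is far from the weight and root hyperplanes that $\mu$ does not lie on. The boundary maps between the pieces are then handled by an ascending chain argument.

Theorem \ref{thm:main} also applies to the compositional parabolic Hilbert schemes of \cite{GSV}. It gives coherent sheaves on affine Gieseker varieties, see Corollary \ref{cor:gieseker}.

\subsection{Rational Cherednik algebras}
We now return to $C=\{x^m=y^n\}$ and drop the coprimality assumption. Write $d=\gcd(m,n)$, $m=dm_0$, $n=dn_0$ and $c=m/n$. The parabolic Hilbert scheme $\PHilb^x(C)$ parametrizes flags of ideals
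\[
I_0\supset I_1\supset\dots\supset I_n=xI_0
\]
with one-dimensional steps. The rational Cherednik algebra $H_c=H_{1,c}(\Sn,\C^n)$ acts on its localized $\C^*$-equivariant homology. At the end of \cite[Section 7.5]{GSV}, the authors ask what this module is for $d>1$, and predict that it has minimal support. We answer their question.

\begin{theorem}\label{thm:cherednik}
For all $m,n\ge1$, the localized equivariant homology of $\PHilb^x(C)$ has no odd part. As an $H_c$-module it is isomorphic to
\[
\bigoplus_{\mu\vdash d}L_c(n_0\mu)^{\oplus\dim V_\mu},
\]
where $V_\mu$ is the irreducible representation of $\mathcal S_d$ labeled by $\mu$. In particular, it is semisimple and has minimal support, and every simple module of minimal support in category $\cO_c$ occurs in it.
\end{theorem}

\begin{example}
For $d=1$ this is \cite[Theorem 1.1]{GSV}, which we use in the proof. For the node $\{x^2=y^2\}$ we get $\Delta_1(2)\oplus\Delta_1(1,1)$. Its spherical part has Hilbert series
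\[
\frac{1+q^3}{(1-q)(1-q^2)}=1+q+2q^2+3q^3+\cdots,
\]
which lists the Euler characteristics of the Hilbert schemes of the node.
\end{example}

\subsection{Relation to other work}
The sheaves in Theorems \ref{thm:curves} and \ref{thm:GKO} are defined by the procedure of \cite{GKO}. What is new is their coherence. In \cite{GKO} the sheaf $\cF_\gamma$ is computed for certain homogeneous elements. Boixeda Alvarez, Hameister and Ma \cite{BHM}, who record coherence as a conjecture, construct coherent sheaves that are expected to agree with $\cF_\gamma$ for homogeneous $\gamma$ in type $A$.

For a single affine Springer fiber, finite generation is close to the results of Yun \cite{Yun} and of Bezrukavnikov and Varshavsky \cite{BV} on the action of the affine Weyl group. Theorem \ref{thm:GKO} requires finitely many generators for all the fibers $\Spr(\epsilon^k\gamma)$ at once. For point counts, the dependence on $k$ is governed by Shalika germs, which Kivinen and Tsai \cite{KT} computed for tame elements of $\GL_n$. Corollary \ref{cor:betti} can be read as a germ expansion for Betti numbers.

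Several ideas in the proof come from elsewhere. Goresky, Kottwitz and MacPherson \cite{GKM} described the intersections with Schubert cells in the equivalued case, and transversality is a weakening of their notion of a good vector. The filtration by coweights is used in \cite[Section 6]{BFN} to prove that $\cA(G,N)$ itself is finitely generated. We use Hensel's lemma in the way familiar from motivic integration \cite{DL}. The chain argument is modeled on Evens' proof of finite generation in group cohomology \cite{Evens}.

Cherednik algebra actions on homogeneous affine Springer fibers were studied in \cite{VV,OY}. In the non-coprime case, \cite{BHM} matches the bigraded character of the positive part of such a fiber with that of the direct sum in Theorem \ref{thm:cherednik}. That result concerns a different space, and it compares characters rather than modules.

We do not identify $\cF_C$ with the complex attached to the braid of $C$, and our bound on $k$ is not effective.

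\subsection{Structure of the paper}
Section \ref{sec:coweights} collects the combinatorics of coweights. In Section \ref{sec:operators} we describe the operators $r_\mu$ and their leading terms, and in Section \ref{sec:fg} we prove Theorem \ref{thm:main}. Theorems \ref{thm:curves} and \ref{thm:GKO} are deduced in Section \ref{sec:sheaves}. The last two sections are independent of the previous ones. Section \ref{sec:characters} studies the Dunkl--Opdam weights of modules in category $\cO_c$, and Section \ref{sec:noncoprime} proves Theorem \ref{thm:cherednik}.

\section{Dominant coweights}\label{sec:coweights}

\subsection{Schubert cells}
Fix a maximal torus $T\subseteq G$ and a set of positive roots with sum $2\rho$. Write $N=\bigoplus_\chi N_\chi$ for the weight decomposition. For a dominant coweight $\lambda$, let $\Gr^\lambda$ be the $G_\OO$-orbit of $\epsilon^\lambda$ in $\Gr=G_\KK/G_\OO$, and let $K_\lambda\subseteq G_\OO$ be the stabilizer of $\epsilon^\lambda$. We use the following standard facts, see for example \cite{MV}.
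\begin{itemize}
\item[(G1)] The cell $\Gr^\lambda$ has dimension $\langle2\rho,\lambda\rangle$. Each connected component of $\Gr$ contains finitely many cells of any given dimension.
\item[(G2)] The group $K_\lambda$ is the semidirect product of the centralizer of $\lambda$ in $G$ with a pro-unipotent group. In particular, it is connected.
\item[(G3)] The convolution map sends $\Gr^\lambda\tw\Gr^\mu$ into $\overline{\Gr^{\lambda+\mu}}$. The preimage of $\Gr^{\lambda+\mu}$ is the $G_\OO$-orbit of $[\epsilon^\lambda,\epsilon^\mu]$, and it maps isomorphically onto $\Gr^{\lambda+\mu}$. In particular, $K_{\lambda+\mu}\subseteq K_\lambda$.
\end{itemize}

\subsection{A linear order}
Choose a total order $\tl$ on the coweight lattice that is compatible with addition and such that $\langle2\rho,\nu\rangle<\langle2\rho,\lambda\rangle$ implies $\nu\lhd\lambda$. A lexicographic order with first coordinate $2\rho$ will do.

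Let $\Gr^{\tl\lambda}$ be the union of the cells $\Gr^\nu$ with $\nu\tl\lambda$ that lie in the same component as $\Gr^\lambda$. By (G1) it is a projective variety, and $\Gr^\lambda$ is open in it. The complement of $\Gr^\lambda$ is either empty or equal to $\Gr^{\tl\lambda^-}$, where $\lambda^-$ is the predecessor of $\lambda$ in this component.

\begin{lemma}\label{lem:order}
Convolution maps $\Gr^{\tl\lambda}\tw\overline{\Gr^\mu}$ into $\Gr^{\tl\lambda+\mu}$. The preimage of $\Gr^{\lambda+\mu}$ is the $G_\OO$-orbit of $[\epsilon^\lambda,\epsilon^\mu]$.
\end{lemma}

\begin{proof}
If $\lambda'\tl\lambda$ and $\mu'\tl\mu$, then $\lambda'+\mu'\tl\lambda+\mu$, with equality only when $\lambda'=\lambda$ and $\mu'=\mu$. Now apply (G3).
\end{proof}

To compare different components, fix a norm on $\pi_1(G)\otimes\mathbb R$ and put
\[
|\lambda|:=\langle2\rho,\lambda\rangle+\|\bar\lambda\|,
\]
where $\bar\lambda$ is the image of $\lambda$ in $\pi_1(G)\otimes\mathbb R$. Only finitely many dominant coweights have $|\lambda|$ below a given bound, and $|\lambda^-|\le|\lambda|$.

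\subsection{Stable translations}

\begin{definition}
Let $M\ge1$, and let $\lambda,\mu$ be dominant coweights. The pair $(\lambda,\mu)$ is \emph{$M$-stable} if, whenever $\chi$ is a root of $G$ or a weight of $N$,
\[
\langle\chi,\mu\rangle>0\ \Longrightarrow\ \langle\chi,\lambda\rangle\ge M,
\qquad
\langle\chi,\mu\rangle<0\ \Longrightarrow\ \langle\chi,\lambda\rangle\le-M.
\]
\end{definition}

\begin{lemma}\label{lem:chain}
Every infinite set of dominant coweights contains a sequence $\lambda_1,\lambda_2,\dots$ such that, for all $i$, the difference $\mu_i=\lambda_{i+1}-\lambda_i$ is dominant, the pair $(\lambda_i,\mu_i)$ is $M$-stable, and $|\lambda_i|<|\lambda_{i+1}|$.
\end{lemma}

\begin{proof}
Start with a sequence along which $|\lambda_i|$ increases strictly. Pass to a subsequence along which each of the finitely many integer sequences $\langle\chi,\lambda_i\rangle$ is constant, strictly increasing or strictly decreasing. After finitely many terms are discarded, the increasing sequences are at least $M$ and the decreasing ones are at most $-M$. For a positive root the sequence is nonnegative, so it is not decreasing. Hence $\mu_i$ is dominant.
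\end{proof}

\section{Geometric operators}\label{sec:operators}

Throughout, $H_*$ denotes Borel--Moore homology with complex coefficients. For an ind-variety it is the colimit over closed subvarieties of finite type. We fix $v\in N_\KK$, and write $\Spr^\lambda$ and $\Spr^{\tl\lambda}$ for the intersections of $\Spr(v)$ with $\Gr^\lambda$ and $\Gr^{\tl\lambda}$. All constructions in this section are equivariant for any torus $S\subseteq G$ fixing $v$.

\subsection{The operators \texorpdfstring{$r_\mu$}{r}}
Recall that $\cA(G,N)=H_*^{G_\OO}(\mathcal R)$, where
\[
\mathcal R=\{([h],w): [h]\in\Gr,\ w\in N_\OO\cap hN_\OO\}.
\]
It is a finitely generated commutative algebra containing $H^*_G(\pt)$, see \cite[Sections 5 and 6]{BFN}. The subalgebra $H_G^*(\pt)$ acts on the homology of $\Spr(v)$ by the characteristic classes of the torsor $G_\KK\to\Gr$.

Over $\Gr^\mu$, the subspaces $N_\OO\cap hN_\OO$ have constant finite codimension in $N_\OO$, so they define a map to a finite-dimensional Grassmannian. Take the closure of its graph in the product with $\overline{\Gr^\mu}$, and resolve singularities equivariantly. This gives a smooth projective $G_\OO$-variety $Z$ with
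\begin{itemize}
\item a map $z\mapsto[h_z]$ to $\overline{\Gr^\mu}$ that is an isomorphism over $\Gr^\mu$, and
\item an equivariant family of subspaces $W_z\subseteq N_\OO\cap h_zN_\OO$, of constant codimension in $N_\OO$, with equality over $\Gr^\mu$.
\end{itemize}
The total space of this family maps properly to $\mathcal R$. Let $r_\mu\in\cA(G,N)$ be the image of its fundamental class.

Since $r_\mu$ comes from a smooth correspondence, the convolution action of \cite{HKW,GK,GKO} takes the following explicit form, compare \cite[Section 4.2.1]{GK}. Let $P\subseteq\Spr(v)$ be a closed subvariety of finite type, and let $\pi\colon P\tw Z\to P$ be the associated bundle with fiber $Z$. The spaces $N_\OO/W_z$ form a vector bundle on $P\tw Z$, with a section
\[
s\colon[g,z]\mapsto g^{-1}v\bmod W_z.
\]
On the zero locus of $s$ we have $g^{-1}v\in h_zN_\OO$. Hence the proper map $\mathsf c\colon[g,z]\mapsto[gh_z]$ sends this zero locus to $\Spr(v)$. On $H_*(P)$ we then have
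\begin{equation}\label{eq:rmu}
r_\mu=\mathsf c_*\circ s^!\circ\pi^*,
\end{equation}
where $s^!$ is the refined Gysin map, that is, the cap product with the pullback of the Thom class along $s$. Exchanging the two projections of $\mathcal R$ would only relabel the classes $r_\mu$.

\subsection{Leading terms}
Put
\[
U_\lambda:=\epsilon^\lambda N_\OO=\bigoplus_\chi\epsilon^{\langle\chi,\lambda\rangle}N_{\chi,\OO},
\qquad
X_\lambda:=\{g\in G_\OO: g^{-1}v\in U_\lambda\},
\]
so that $\Spr^\lambda=X_\lambda/K_\lambda$. The finite-dimensional space $E:=U_\lambda/(U_\lambda\cap U_{\lambda+\mu})$ is a $K_{\lambda+\mu}$-module. The map
\[
s\colon X_\lambda\to E,\qquad g\mapsto g^{-1}v,
\]
defines a section of the associated bundle on $X_\lambda/K_{\lambda+\mu}$. Its zero locus is $(X_\lambda\cap X_{\lambda+\mu})/K_{\lambda+\mu}$. Consider the smooth projection and the closed embedding
\[
p\colon X_\lambda/K_{\lambda+\mu}\to\Spr^\lambda,\qquad
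\iota\colon(X_\lambda\cap X_{\lambda+\mu})/K_{\lambda+\mu}\hookrightarrow\Spr^{\lambda+\mu}.
\]
We define
\[
\theta_{\lambda,\mu}:=\iota_*\circ s^!\circ p^*\colon H_*(\Spr^\lambda)\to H_*(\Spr^{\lambda+\mu}).
\]

\begin{lemma}\label{lem:leading}
Formula \eqref{eq:rmu} gives a map $r_\mu\colon H_*(\Spr^{\tl\lambda})\to H_*(\Spr^{\tl\lambda+\mu})$, and for every class $\alpha\in H_*(\Spr^{\tl\lambda})$
\[
(r_\mu\alpha)|_{\Spr^{\lambda+\mu}}=\theta_{\lambda,\mu}\bigl(\alpha|_{\Spr^\lambda}\bigr).
\]
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{lem:order}. By the same lemma, the preimage of $\Gr^{\lambda+\mu}$ in $\Spr^{\tl\lambda}\tw Z$ is the open set of points $[g\epsilon^\lambda,\epsilon^\mu]$ with $g\in X_\lambda$. This set is $X_\lambda/K_{\lambda+\mu}$. On it, $\pi$ restricts to $p$. Multiplication by $\epsilon^\lambda$ identifies $N_\OO/(N_\OO\cap\epsilon^\mu N_\OO)$ with $E$ and matches the two sections, and $\mathsf c$ restricts to $\iota$. Each of the three operations in \eqref{eq:rmu} commutes with restriction to open sets.
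\end{proof}

\section{Finite generation}\label{sec:fg}

\subsection{Transverse vectors}
In Definition \ref{def:transverse} it is enough to consider cocharacters of $T$, and these give only finitely many subspaces $N_{\lambda\le j}$.

\begin{lemma}\label{lem:generic}
The transverse vectors are the $\KK$-points of a dense open subset of $N$.
\end{lemma}

\begin{proof}
Each subspace $N'=N_{\lambda\le j}$ is stable under some Borel subgroup $B$. The map $G\times^BN'\to N$ is proper, and the image of its differential at $[g,v']$ is $g(\fg\cdot v'+N')$. So the vectors that fail the condition for $N'$ are the critical values of this map. They form a closed subset, which is a proper subset by generic smoothness.
\end{proof}

From now on $v$ is transverse. Choose $b\ge0$ such that $v_0:=\epsilon^bv$ lies in $N_\OO$. Let $G_\ell$ be the kernel of $G_\OO\to G(\OO/\epsilon^\ell)$.

\begin{lemma}\label{lem:hensel}
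There is an integer $e\ge0$ with the following property. Let $N'=N_{\lambda\le j}$ with $j\ge0$, put $N''=N/N'$, and define
\[
\phi\colon G_\OO\to N''_\OO,\qquad\phi(g)=g^{-1}v_0\bmod N'.
\]
Suppose that $\ell>e$ and $\phi(g)\in\epsilon^{\ell+e}N''_\OO$. Then the coset $gG_\ell$ has a coordinate $\zeta\in\epsilon^\ell\fg_\OO$ such that:
\begin{itemize}
\item[(a)] for every $\ell'\ge\ell$ it induces an isomorphism of varieties $gG_\ell/G_{\ell'}\cong\epsilon^\ell\fg_\OO/\epsilon^{\ell'}\fg_\OO$;
\item[(b)] on this coset $\phi=\phi(g)+A\zeta$, where $A\colon\fg_\OO\to N''_\OO$ is $\OO$-linear and $A\fg_\OO\supseteq\epsilon^eN''_\OO$.
\end{itemize}
\end{lemma}

\begin{proof}
For $g\in G$ put $A_g(\xi)=-\xi g^{-1}v_0\bmod N'$. Consider the ideal of $\OO[G]$ generated by the coordinates of $\phi$ and the minors of $A_g$ of size $\dim N''$. By transversality it has no zeros over $\overline\KK$. By the Nullstellensatz it contains $\epsilon^e$ for some $e$, and we take one $e$ that works for all $N'$.

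Let $g$ be as in the statement and put $A=A_g$. Since $\phi(g)\equiv0\bmod\epsilon^{e+1}$, one of the minors of $A$ has valuation at most $e$. By Cramer's rule there is an $\OO$-linear map $\sigma\colon N''_\OO\to\fg_\OO$ with $A\sigma=\epsilon^e$.

The map $\xi\mapsto g\exp\xi$ identifies $\epsilon^\ell\fg_\OO$ with $gG_\ell$, compatibly with all truncations. We have
\[
\phi(g\exp\xi)=\phi(g)+A\xi+Q(\xi),
\]
where $Q$ is a power series over $\OO$ with no terms of degree below $2$. Put
\[
\zeta:=\xi+\epsilon^{-e}\sigma Q(\xi).
\]
Then (b) holds. If $\xi,\xi'\in\epsilon^\ell\fg_\OO$ are congruent modulo $\epsilon^i$, then $Q(\xi)\equiv Q(\xi')$ modulo $\epsilon^{i+\ell}$. Since $\ell>e$, we get $\zeta-\zeta'\equiv\xi-\xi'$ modulo $\epsilon^{i+1}$. So $\xi\mapsto\zeta$ is a unitriangular polynomial automorphism of every truncation, which proves (a).
\end{proof}

\subsection{Stability of the leading term}
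We now come to the main step. Put
\[
M:=\max\{b,\ (\dim N+1)(2e+1)\}.
\]

\begin{proposition}\label{prop:stable}
If $(\lambda,\mu)$ is $M$-stable, then $\theta_{\lambda,\mu}$ is an isomorphism, both in ordinary and in $S$-equivariant homology.
\end{proposition}

\begin{proof}
The equivariant statement follows from the ordinary one by the spectral sequence of the Borel construction. We show that each of $p^*$, $\iota_*$ and $s^!$ is an isomorphism.

\emph{Step 1: the map $p^*$.} By stability, $\lambda$ and $\lambda+\mu$ are annihilated by the same roots. By (G2), the fiber $K_\lambda/K_{\lambda+\mu}$ of $p$ is then a homogeneous space of a unipotent group, and hence an affine space. So $p^*$ is an isomorphism.

\emph{Step 2: the map $\iota_*$.} Let $g\in X_{\lambda+\mu}$, and consider the $\chi$-component of $g^{-1}v$. If $\langle\chi,\mu\rangle\ge0$, this component clearly lies in $U_\lambda$. If $\langle\chi,\mu\rangle<0$, then $\langle\chi,\lambda\rangle\le-b$, and it lies in $U_\lambda$ because $g^{-1}v\in\epsilon^{-b}N_\OO$. Thus $X_{\lambda+\mu}\subseteq X_\lambda$, and $\iota$ is an isomorphism.

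\emph{Step 3: the map $s$ on small cosets.} By the pigeonhole principle, there is an integer $j$ with $0\le j\le(2e+1)\dim N$ such that no number $\langle\chi,\lambda\rangle$ lies strictly between $j$ and $j+2e+1$. Call a weight $\chi$ of $N$ \emph{shallow} if $\langle\chi,\lambda\rangle\le j$, and \emph{deep} otherwise. Put
\[
N'=N_{\lambda\le j},\qquad\ell=b+j+e+1,
\]
and let $U''$ be the image of $\epsilon^bU_\lambda$ in $N''_\KK$. For deep $\chi$ we have $b+\langle\chi,\lambda\rangle\ge\ell+e$, so
\begin{equation}\label{eq:deep}
U''\subseteq\epsilon^{\ell+e}N''_\OO.
\end{equation}
The set $X_\lambda$ is defined by the condition $g^{-1}v_0\in\epsilon^bU_\lambda$. Its shallow components depend only on $g^{-1}v_0$ modulo $\epsilon^{b+j}$, and hence only on the coset $gG_\ell$. Its deep components say that $\phi(g)\in U''$.

The space $E$ involves only weights with $\langle\chi,\mu\rangle>0$. These are deep, because $\langle\chi,\lambda\rangle\ge M>j$. So $s$ is the composition of $\phi$ with a linear surjection $U''\to E$.

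Choose $\ell'\ge\ell$ so large that $G_{\ell'}\subseteq K_{\lambda+\mu}$ and that $X_\lambda$ and $s$ descend to $G_\OO/G_{\ell'}$. Put $X=X_\lambda/G_{\ell'}$, and consider the projection
\[
\beta\colon X\to G_\OO/G_\ell.
\]
Take $g\in X_\lambda$. By \eqref{eq:deep}, Lemma \ref{lem:hensel} applies to $g$, and $U''\subseteq A(\epsilon^\ell\fg_\OO)$. In the coordinate $\zeta$, the set $X_\lambda\cap gG_\ell$ is the linear subspace $\{\zeta:A\zeta\in U''\}$, and $\phi$ maps it onto $U''$. We conclude that \emph{every nonempty fiber of $\beta$ is an affine space on which $s$ is a surjective affine-linear map to $E$.}

\emph{Step 4: the map $s^!$.} Let $K=K_{\lambda+\mu}/G_{\ell'}$, a connected algebraic group. Then $X\to\overline X:=X_\lambda/K_{\lambda+\mu}$ is a principal $K$-bundle. The pullback of the Thom class is a morphism
\[
\C_{\{s=0\}}\to\C_{\overline X}[2\dim E]
\]
in the derived category of $\overline X$, and $s^!$ is dual to the map it induces on $H^*_c$. Let $\mathcal C$ be its cone. We must show that $H_c^*(\overline X,\mathcal C)=0$.

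Let $\mathcal C_X$ be the pullback of $\mathcal C$ to $X$. For a surjective affine-linear map from an affine space, the Gysin map is an isomorphism. By Step 3 and base change, all stalks of $R\beta_!\mathcal C_X$ vanish. Hence $H^*_c(X,\mathcal C_X)=0$. Since $K$ is connected, there is a spectral sequence
\[
H^i_c(\overline X,\mathcal C)\otimes H^{i'}_c(K)\Longrightarrow H^{i+i'}_c(X,\mathcal C_X).
\]
If $H^*_c(\overline X,\mathcal C)$ were nonzero, its top degree part tensored with $H_c^{2\dim K}(K)$ would survive. So it vanishes.
\end{proof}

\begin{remark}
The isomorphism does not come from a fibration $\Spr^{\lambda+\mu}\to\Spr^\lambda$. Take $G=\mathrm{PGL}_2$, $N=\fg$ and $v=\mathrm{diag}(\epsilon^i,-\epsilon^i)$ with $i\ge1$. For large $\lambda$, the variety $\Spr^\lambda$ consists of two copies of $\mathbb A^i$. For the fundamental coweight $\mu$, the map $p$ sends each copy in $\Spr^{\lambda+\mu}$ onto a hyperplane. This is why we work upstairs in $G_\OO$, with cosets of $G_\ell$ rather than of $K_\lambda$.
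\end{remark}

\subsection{Proof of Theorem \ref{thm:main}}
We treat the $S$-equivariant case, allowing $S$ to be trivial. Let
\[
Z_\lambda\subseteq H^S_*(\Spr^\lambda)
\]
be the image of the restriction map from $H^S_*(\Spr^{\tl\lambda})$. It is a submodule of a finitely generated $H^*_S(\pt)$-module. By Lemma \ref{lem:leading} we have $\theta_{\lambda,\mu}(Z_\lambda)\subseteq Z_{\lambda+\mu}$.

Call a dominant coweight $\nu$ \emph{redundant} if $\nu=\lambda+\mu$ for some dominant $\lambda,\mu$ with
\[
|\lambda|<|\nu|\qquad\text{and}\qquad\theta_{\lambda,\mu}(Z_\lambda)=Z_\nu.
\]
We claim that all but finitely many $\nu$ are redundant. Otherwise Lemma \ref{lem:chain} gives a sequence $\lambda_1,\lambda_2,\dots$ of coweights that are not redundant and such that all pairs $(\lambda_i,\mu_i)$ are $M$-stable. By Proposition \ref{prop:stable}, the maps $\theta_{\lambda_i,\mu_i}$ identify all the modules $H^S_*(\Spr^{\lambda_i})$ with $H^S_*(\Spr^{\lambda_1})$. The $Z_{\lambda_i}$ then form a strictly ascending chain of submodules of a noetherian module, which is impossible.

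Let $F_\nu$ be the image of $H^S_*(\Spr^{\tl\nu})$ in $H^S_*(\Spr(v))$. Let $F$ be the $\cA(G,N)$-submodule generated by the $F_\nu$ with $\nu$ not redundant. We show that $F_\nu\subseteq F$ for all $\nu$, by induction on $|\nu|$ with ties broken by $\tl$.

We may assume that $\nu=\lambda+\mu$ is redundant. Let $\alpha\in H^S_*(\Spr^{\tl\nu})$. By Lemma \ref{lem:leading}, there is $\alpha'\in H^S_*(\Spr^{\tl\lambda})$ such that $\alpha-r_\mu\alpha'$ restricts to zero on $\Spr^\nu$. By the localization sequence, this difference comes from $H^S_*(\Spr^{\tl\nu^-})$, or is zero if $\nu$ has no predecessor. Therefore
\[
F_\nu\subseteq r_\mu F_\lambda+F_{\nu^-}\subseteq F.
\]
The spaces $F_\nu$ span the homology, so $F=H^S_*(\Spr(v))$.

It remains to check that each $F_\nu$ is finitely generated over $H^*_G(\pt)$. This is clear when $S$ is trivial. In general, let $\widetilde P\subseteq G_\KK/G_1$ be the preimage of $\Spr^{\tl\nu}$. It is a principal $G$-bundle, and $S$ acts freely on it because $G_1$ is pro-unipotent. Up to a shift, $H_*^S(\Spr^{\tl\nu})$ is the $G$-equivariant homology of the finite type space $S\backslash\widetilde P$. This is finitely generated over $H^*_G(\pt)$. \qed

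\begin{remark}
Some hypothesis on $v$ is needed. For $G=\C^*$, $N=\C$ and $v=0$ we have $\cA(G,N)=\C[r_1,r_{-1}]$ and $\Spr(v)=\Z$. One generator acts as a shift and the other acts as zero, so the homology is not finitely generated.
\end{remark}

\section{Coherent sheaves}\label{sec:sheaves}

\subsection{Adding a flavor torus}
Let $\kappa\colon\C^*\to\GL(N)$ commute with $G$, and put $\widetilde G=G\times\C^*$. The affine Grassmannian of $\widetilde G$ is $\Gr\times\Z$, and the fiber of $v$ for $\widetilde G$ is
\[
\bigsqcup_{k\in\Z}\Spr\bigl(\kappa(\epsilon)^kv\bigr).
\]
The equivariant parameter of the factor $\C^*$ acts by zero on its homology. The quotient of $\cA(\widetilde G,N)$ by this parameter is a graded algebra $\bigoplus_{k\in\Z}\cA_k$ with $\cA_0=\cA(G,N)$. Its nonnegative part is the algebra used in \cite{BFN2,GKO} to define the partial resolution $\Proj\bigoplus_{k\ge0}\cA_k$ of the Coulomb branch. Let $\cF_v$ be the sheaf on this variety defined by the graded module
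\[
\mathbb F_v:=\bigoplus_{k\ge0}H_*\bigl(\Spr(\kappa(\epsilon)^kv)\bigr).
\]
Replacing $v$ by $\kappa(\epsilon)^kv$ shifts this module by $k$, up to truncation.

\begin{proposition}\label{prop:coherent}
Suppose that $v$ is transverse for $\widetilde G$. Then $\mathbb F_v$ is finitely generated over $\bigoplus_{k\ge0}\cA_k$, and $\cF_v$ is coherent. For $k\gg0$, the sheaf $\cF_{\kappa(\epsilon)^kv}$ has no higher cohomology, and its space of global sections is $H_*(\Spr(\kappa(\epsilon)^kv))$. The same holds in $S$-equivariant homology.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:main} for $\widetilde G$, the sum of the homology groups over all $k\in\Z$ is finitely generated over $\bigoplus_{k\in\Z}\cA_k$. Adjoin a variable of degree $-1$ to the algebra and to the module, and take $\C^*$-invariants. This produces $\bigoplus_{k\ge0}\cA_k$ and $\mathbb F_v$. By Hilbert's theorem on invariants, the first is a finitely generated algebra and the second is a finitely generated module over it. The remaining claims are Serre's theorems. They hold because the local cohomology of a finitely generated graded module along the irrelevant ideal vanishes in large degrees.
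\end{proof}

\subsection{Affine Springer fibers}

\begin{proof}[Proof of Theorem \ref{thm:GKO}]
Take $N=\fg$, and let $\kappa$ be the scaling action. We check that $\gamma$ is transverse for $\widetilde G$. The subspaces in Definition \ref{def:transverse} are the spaces $\fg_{\lambda\le j}$, where $\lambda$ is a cocharacter of $G$ and $j$ is now an arbitrary integer. Every element $\gamma'$ of the $\widetilde G$-orbit of $\gamma$ is regular semisimple and nonzero.

If $j<0$, then $\fg_{\lambda\le j}$ consists of nilpotent elements and misses the orbit. Let $j\ge0$, and identify $\fg^*$ with $\fg$ by an invariant form. The annihilator of $\fg_{\lambda\le j}$ consists of nilpotent elements. The annihilator of $[\fg,\gamma']$ is the centralizer of $\gamma'$, which consists of semisimple elements. Hence $[\fg,\gamma']+\fg_{\lambda\le j}=\fg$. Parts (a) and (b) now follow from Proposition \ref{prop:coherent}.

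In (c), each $\Spr(\epsilon^k\gamma)$ is a projective variety \cite{KL}, so its homology is finite-dimensional. The algebra $\bigoplus_{k\geq0}\cA_k$ is generated over $\cA_0$ by finitely many bihomogeneous elements with $k>0$. The $\cA_0$-span of a finite set of generators of $\mathbb F_\gamma$ is finite-dimensional. So $\mathbb F_\gamma$ is a finitely generated bigraded module over a polynomial ring in these elements, and the Hilbert--Serre theorem applies.
\end{proof}

\subsection{Singular curves}
Let $C$ be reduced, and identify $x$ with $\epsilon$. Then $\cO_C$ is a free $\OO$-module with basis $1,y,\dots,y^{n-1}$. Let $b_1$ be the first basis vector and $Y$ the matrix of multiplication by $y$. The vector $b_1$ is cyclic for $Y$, and $Y$ is regular semisimple because $C$ is reduced.

Take $G=\GL_n$ and $N=\C^n\oplus\gln$, with $\kappa$ scaling the second summand. We use two known identifications.
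\begin{itemize}
\item[(H1)] We have $\Spr(b_1,Y)\cong\Hilb(C)$ by \cite[Theorem 3.5]{GK}. The pair $(b_1,\epsilon^kY)$ is $G_\KK$-conjugate to the pair attached to $C_k$, so $\Spr(b_1,\epsilon^kY)\cong\Hilb(C_k)$. Here the number of points agrees with the grading by $\pi_0(\Gr)$, up to a sign and a shift linear in $k$.
\item[(H2)] By \cite[Section 3]{BFN2} we have $\cA_k=H^0(\Hilb_n(\C^2),\cO(k))$ for $k\ge0$. In particular, $\cA_0=\C[\xi_1,\dots,\xi_n,\eta_1,\dots,\eta_n]^{\Sn}$. If $q$ records the number of points and $t$ the homological degree, then $\xi_i$ has weight $q$ and $\eta_i$ has weight $q^{-1}t^{-2}$.
\end{itemize}

The next lemma is the computation made in \cite[Section 7.4]{GSV}.

\begin{lemma}\label{lem:cyclic}
Let $X$ be a regular semisimple matrix with a cyclic vector $b'$. If $B$ is a nilpotent matrix and $w$ is a covector with $[X,B]+b'w=0$, then $B=0$ and $w=0$.
\end{lemma}

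\begin{proof}
In an eigenbasis for $X$, all coordinates of $b'$ are nonzero. The diagonal entries of the equation give $w=0$. Then $B$ commutes with $X$, so it is both diagonal and nilpotent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
We check that $(b_1,Y)$ is transverse for $\widetilde G$. Each subspace $N'$ in Definition \ref{def:transverse} is the sum of a subspace of $\C^n$ and a space $(\gln)_{\lambda\le j}$ with $j\in\Z$. If $j<0$, then $N'$ misses the orbit, since $Y$ is not nilpotent. Let $j\ge0$, and let $(b',X)$ be a point of the orbit. A covector $(w,B)$ that annihilates $N'$ has $B$ nilpotent. If it also annihilates $\gln\cdot(b',X)$, then $[X,B]+b'w=0$, so it vanishes by Lemma \ref{lem:cyclic}.

Put $\cF_C:=\cF_{(b_1,Y)}$. By Proposition \ref{prop:coherent}, (H1) and (H2), it is coherent and has the stated twisting and cohomological properties. The two gradings make it equivariant.

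A homogeneous symmetric polynomial of positive degree in the $\eta_i$ lowers the number of points, so it acts locally nilpotently on $\mathbb F_{(b_1,Y)}$. By finite generation it acts nilpotently. Hence the support lies over $\{\eta_1=\dots=\eta_n=0\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:betti}]
For $k\gg0$, the series is the equivariant Euler characteristic of $\cF_C\otimes\cO(k)$. Apply the localization formula in equivariant $K$-theory. The fixed points of $\Hilb_n(\C^2)$ are labeled by partitions $\nu$. Up to a common monomial $\mathsf m$, the fiber of $\cO(1)$ at $\nu$ has weight $q^{\mathsf n(\nu)}(qt^2)^{-\mathsf n(\nu^t)}$.
\end{proof}

\subsection{Gieseker varieties}
Suppose that $C$ is reduced and that $y$ does not divide $f$. Following \cite{GSV}, let $\CPHilb^{r,y}(C)$ parametrize chains of ideals of finite codimension
\[
\cO_C\supseteq J^0\supseteq\dots\supseteq J^r=yJ^0.
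\]
By \cite[Section 8.4]{GSV}, it is the fiber of $v=(b_1,\mathrm{Id},\dots,\mathrm{Id},Y)$ for $G=\GL_n^{\times r}$ and the representation $N=\C^n\oplus\gln^{\oplus r}$ of the framed cyclic quiver. By \cite{NT}, the algebra $\cA(G,N)$ is the algebra of functions on the Gieseker variety $\mathcal M(n,r)$.

\begin{corollary}\label{cor:gieseker}
The $\C[\mathcal M(n,r)]$-module $H_*(\CPHilb^{r,y}(C))$ is finitely generated.
\end{corollary}

\begin{proof}
Given a point of the orbit of $v$, assemble its $r$ matrices into a cyclic block matrix $X$ of size $nr$. The eigenvalues of $X$ are the $r$-th roots of those of $Y$, which are distinct and nonzero. So $X$ is regular semisimple, and the framing vector $b'$ is cyclic for it.

Assemble a covector in the same way into a pair $(w,B)$. If it annihilates $N_{\lambda\le j}$ with $j\ge0$, then $B$ strictly lowers $\lambda$-weights and is nilpotent. If it annihilates the tangent space to the orbit, then $[X,B]+b'w=0$. By Lemma \ref{lem:cyclic}, the vector $v$ is transverse, and Theorem \ref{thm:main} applies.
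\end{proof}

\section{Representation theory of \texorpdfstring{$H_c$}{Hc}}\label{sec:characters}

We follow the conventions of \cite[Section 3]{GSV} for the algebra $H_c$, its Dunkl--Opdam elements $u_1,\dots,u_n$, the category $\cO_c$, and the modules $\Delta_c(\nu)$ and $L_c(\nu)$. We fix $c=m_0/n_0>0$ in lowest terms and let $n$ vary. The assignment $[\Delta_c(\nu)]\mapsto s_\nu$ identifies $K_0(\cO_c)$ with the symmetric functions of degree $n$. We use the following results of \cite{EGL} and \cite{Wilcox}.
\begin{itemize}
\item[(M)] For $n=dn_0$, the simple modules of minimal support are the $L_c(n_0\mu)$ with $\mu\vdash d$, and the class of $L_c(n_0\mu)$ is the plethysm $s_\mu[p_{n_0}]$. A module in $\cO_c$ all of whose composition factors are of this form is semisimple.
\end{itemize}

\subsection{Stable characters}
For $V\in\cO_c$ and $\mathtt w\in\C^n$, let $V_{\mathtt w}$ be the generalized weight space for the $u_i$. We write $\ct$ for the content of a box.

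\begin{definition}
A \emph{filling of $\nu$ of weight $\mathtt w$} is a bijection $\beta$ from $\{1,\dots,n\}$ to the boxes of $\nu$ such that the numbers $a_i:=\mathtt w_i+c\,\ct(\beta(i))$ are integers, and the pairs $(a_i,i)$ increase lexicographically along rows and down columns.
\end{definition}

In this language, the Mackey formula of \cite[Section 4]{GSV} says that $\dim\Delta_c(\nu)_{\mathtt w}$ is the number of fillings of weight $\mathtt w$ with all $a_i\ge0$. Adding $1$ to every $\mathtt w_i$ adds $1$ to every $a_i$ and does not change the set of fillings. Standard modules span $K_0(\cO_c)$, so for every $V\in\cO_c$ the number
\[
\ch V(\mathtt w):=\dim V_{\mathtt w+(j,\dots,j)},\qquad j\gg0,
\]
is well defined. We call the function $\ch V$ the \emph{stable character} of $V$. It is additive in $V$, and $\ch s_\nu(\mathtt w)$ is the number of all fillings of $\nu$ of weight $\mathtt w$.

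\begin{lemma}\label{lem:injective}
The map $\ch$ is injective on $K_0(\cO_c)$.
\end{lemma}

\begin{proof}
For each $\nu$ we construct a weight $\mathtt w$ such that $\ch s_\nu(\mathtt w)\ne0$, and such that $\ch s_{\nu'}(\mathtt w)\neq0$ only if $\nu'$ dominates $\nu$. This triangularity proves the lemma.

To each box in row $\varrho$ of $\nu$, assign a generic real number $\vartheta$ with $|\vartheta-3c\varrho|<c/2$. The numbers $\vartheta+c\,\ct$ then increase along rows and down columns. Label the boxes by $1,\dots,n$ so that the fractional parts $\varepsilon_i$ of these numbers increase. Put $\mathtt w_i=\vartheta_i-\varepsilon_i$. The labeling is a filling of $\nu$ of weight $\mathtt w$.

Let $\beta'$ be a filling of $\nu'$ of weight $\mathtt w$, with associated integers $a_i'$. The numbers
\[
a'_i+\varepsilon_i=\vartheta_i+c\,\ct(\beta'(i))
\]
increase down the columns of $\nu'$, while the content decreases. So two labels in the same column of $\nu'$ have values of $\vartheta$ more than $c$ apart, and therefore lie in different rows of $\nu$. This implies that $\nu'$ dominates $\nu$.
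\end{proof}

\subsection{Multiplication by \texorpdfstring{$p_{n_0}$}{a power sum}}
Functions on $\sqcup_n\C^n$ form a commutative ring under the shuffle product
\[
(\varphi*\psi)(\mathtt w)=\sum_{J\subseteq\{1,\dots,n\}}\varphi(\mathtt w_J)\,\psi(\mathtt w_{J^c}),
\]
where $\mathtt w_J$ is the subword of $\mathtt w$ indexed by $J$. For $k\le l$, let $h_{k,l}$ be the function counting the fillings of a single row of boxes with contents $k,\dots,l-1$. Thus $h_{k,k}=1$, and we set $h_{k,l}=0$ for $k>l$. Since $cn_0$ is an integer,
\begin{equation}\label{eq:periodic}
h_{k+n_0,\,l+n_0}=h_{k,l}.
\end{equation}

For any integer $R$ that is at least the number of rows of $\nu$, we have the Jacobi--Trudi formula
\begin{equation}\label{eq:JT}
\ch s_\nu=\det\bigl(h_{1-i,\,l_j}\bigr)_{i,j=1}^R,\qquad l_j=\nu_j-j+1.
\end{equation}
Indeed, expand the determinant at a weight $\mathtt w$, and group the terms according to the content of the box that receives each label $i$. This fixes the integers $a_i$, and hence a total order on the labels. The Lindstr\"om--Gessel--Viennot involution exchanges tails of rows and preserves the content attached to each label. It therefore cancels all terms except the fillings of $\nu$.

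\begin{lemma}\label{lem:multiplicative}
For every symmetric function $g$ we have $\ch(p_{n_0}g)=\ch(p_{n_0})*\ch(g)$.
\end{lemma}

\begin{proof}
Fix an integer $R_0$, put $R=R_0+n_0$, and let $g=s_\nu$ with $|\nu|\le R_0$. By the Murnaghan--Nakayama rule, $\ch(p_{n_0}s_\nu)$ is the sum over $j$ of the determinants obtained from \eqref{eq:JT} by replacing $l_j$ with $l_j+n_0$.

By \eqref{eq:periodic} we have $h_{1-i,\,l+n_0}=h_{1-(i+n_0),\,l}$. Hence this sum equals the sum over $i$ of the determinants in which row $i$ is replaced by the row with index $i+n_0$. Both sums are the derivative of the determinant in the same direction.

The terms with $i\le R_0$ have a repeated row and vanish. In the other terms, the entries in rows $1,\dots,R_0$ and columns $R_0+1,\dots,R$ are zero. So each of these terms is $\ch s_\nu$ times a determinant of size $n_0$ that does not depend on $\nu$. Thus
\[
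\ch(p_{n_0}s_\nu)=\varphi*\ch s_\nu
\]
with $\varphi$ independent of $\nu$. Taking $\nu=\emptyset$ gives $\varphi=\ch p_{n_0}$.
\end{proof}

\section{The curve \texorpdfstring{$\{x^m=y^n\}$}{xm=yn}}\label{sec:noncoprime}

Let $C=\{x^m=y^n\}$. We grade its functions by $\deg x=n_0$ and $\deg y=m_0$, and consider the corresponding $\C^*$-action. Let $U$ be the equivariant homology of $\PHilb^x(C)$, with the equivariant parameter specialized to $1$. Let $\cL_i$ be the line bundle with fiber $I_{i-1}/I_i$.

We use the action of $H_c$ on $U$ given by \cite{GK,Webster}, in the normalization of \cite[Sections 7.3 and 7.5]{GSV}. We need only two of its properties. It preserves the parity of the homological degree, and
\begin{equation}\label{eq:dictionary}
c_1(\cL_i)\quad\text{acts as}\quad n_0u_{n+1-i}+m_0(n-1).
\end{equation}
By the localization theorem, $U$ is the homology of the variety of flags of graded ideals. Its generalized weight space $U_{\mathtt w}$ is the homology of the locus $P^{\mathtt w}$ on which $\cL_i$ has degree $n_0\mathtt w_{n+1-i}+m_0(n-1)$ for all $i$.

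\begin{lemma}
The module $U$ belongs to $\cO_c$.
\end{lemma}

\begin{proof}
If $I_0$ is a graded ideal of codimension $\ell$, then the degrees in $I_0/xI_0$ add up to $n_0\ell$ plus a constant. The Euler element is $\sum u_i$ up to a constant. So its generalized eigenspaces in $U$ are finite-dimensional, and its eigenvalues are bounded below.

Consequently, every nonzero subquotient of $U$ receives a nonzero map from a standard module, and therefore has one of finitely many Euler eigenvalues. The sum of these generalized eigenspaces in $U$ is finite-dimensional. Hence $U$ has finite length, with composition factors of the form $L_c(\nu)$.
\end{proof}

\begin{proposition}\label{prop:character}
We have $\ch U^{\mathrm{odd}}=0$ and $\ch U^{\mathrm{even}}=(\ch p_{n_0})^{*d}$.
\end{proposition}

\begin{proof}
Let $\Fl^{\mathtt w}$ be the variety of flags $I_0\supset\dots\supset I_n=xI_0$ of graded $y$-stable lattices in $\cO_C[x^{-1}]$, with the degrees of the $\cL_i$ prescribed by $\mathtt w$ as above. The degrees occurring in such a lattice are bounded below in terms of $\mathtt w$. Also, $\cO_C$ contains all elements of $\cO_C[x^{-1}]$ of sufficiently large degree. So for $j\gg0$, multiplication by $x^j$ is an isomorphism
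\[
\Fl^{\mathtt w}\cong P^{\mathtt w+(j,\dots,j)}.
\]
Hence the stable characters of $U^{\mathrm{even}}$ and $U^{\mathrm{odd}}$ at $\mathtt w$ are the even and odd total Betti numbers of $\Fl^{\mathtt w}$.

The variety $\Fl^{\mathtt w}$ is an open and closed part of the $\C^*$-fixed locus in the affine Springer fiber of the homogeneous regular semisimple element $Y$. It is therefore a union of Hessenberg varieties, and it is smooth and projective, see \cite{GKM} or \cite[Section 5]{OY}.

The curve $C$ has $d$ branches, each isomorphic to $C'=\{x^{m_0}=y^{n_0}\}$. Accordingly, $\cO_C[x^{-1}]$ is a product of $d$ fields $\C((\varpi))$, with $\deg\varpi=1$. The torus $(\C^*)^d$ scaling the factors acts on $\Fl^{\mathtt w}$. A fixed flag is a direct sum of flags in the factors, where at each step exactly one summand drops. A graded lattice in a single factor is spanned by powers of $\varpi$, so the fixed points are isolated. By the Bia\l ynicki-Birula decomposition, $\Fl^{\mathtt w}$ has no odd homology, and its total Betti number is the number of fixed points.

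A fixed point amounts to a graded flag on each branch, together with a shuffle of their steps. Thus $\ch U^{\mathrm{even}}=\varphi^{*d}$, where $\varphi$ counts the graded flags of lattices for $C'$.

For $C'$, the constant in \eqref{eq:dictionary} is $m_0(n_0-1)$ rather than $m_0(n-1)$. This makes no difference to $\varphi$, because multiplication by $\varpi$ raises all degrees by $1$. By \cite[Theorem 1.1]{GSV} applied to $C'$, the function $\varphi$ is the stable character of the module $L_c(\triv)$ for $\mathcal S_{n_0}$. By (M), the class of this module is $p_{n_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cherednik}]
By Proposition \ref{prop:character} and Lemma \ref{lem:multiplicative},
\[
\ch U^{\mathrm{odd}}=0,\qquad\ch U^{\mathrm{even}}=\ch(p_{n_0}^d).
\]
By Lemma \ref{lem:injective} we get $U^{\mathrm{odd}}=0$ and
\[
[U]=p_{n_0}^d=\sum_{\mu\vdash d}\dim V_\mu\cdot s_\mu[p_{n_0}].
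\]
By (M), the composition factors of $U$ are the modules $L_c(n_0\mu)$, with multiplicities $\dim V_\mu$, and $U$ is their direct sum.
\end{proof}

\end{document}
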